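# Unconditional uniqueness for Navier–Stokes in $L^\infty_tL^3_x$ and for the three-dimensional quintic wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that distributional solutions of the Navier–Stokes equations in $L^\infty(0,T;L^3(\mathbb R^3))$ are unique and smooth. No time continuity, smallness, finite dissipation or energy inequality is assumed. Uniqueness also holds in $L^\infty_tL^{3,q}_x$ for every $q<\infty$. We also prove that distributional solutions of the defocusing quintic wave equation on $\mathbb R^3$ are unique in $L^\infty_t(\dot H^1\times L^2)$. Both proofs build on the way Chen, Holmer and Shen select a good starting time for the energy-critical Schrödinger equation.

## 1. Introduction

### 1.1. The Navier–Stokes equations

Let $T<\infty$, and let $u_0$ be a divergence-free field on $\mathbb R^3$. A *very weak solution* with datum $u_0$ is a divergence-free field $u\in L^2_{\rm loc}([0,T)\times\mathbb R^3)$ such that
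$$
\int_0^T\!\!\int \big(u\cdot(\partial_t\varphi+\Delta\varphi)+u\otimes u:\nabla\varphi\big)\,dx\,dt+\int u_0\cdot\varphi(0)\,dx=0
$$
for every divergence-free $\varphi\in C_c^\infty([0,T)\times\mathbb R^3)$.

**Previous results.** Fabes, Jones and Rivière [FJR] proved uniqueness of such solutions in $L^s_tL^p_x$ when $2/s+3/p\le1$ and $p>3$. At the endpoint $(s,p)=(\infty,3)$, the known results need an additional hypothesis.

- *Continuity in time.* Furioli, Lemarié-Rieusset and Terraneo [FLT] proved uniqueness in $C([0,T];L^3)$; see also [Me, LM]. Zhan [Z] relaxed continuity at the initial time and allowed a subspace of $L^{3,\infty}$. May [Ma] allows weaker integrability but assumes continuity in $B^{-1}_{\infty,\infty}$.
- *Smallness.* Small solutions in $L^\infty_tL^{3,\infty}_x$ are unique, by Meyer's bilinear estimate [Me].
- *The Leray–Hopf class.* Leray–Hopf solutions in $L^\infty_tL^3_x$ are unique (Kozono–Sohr [KS]) and smooth (Escauriaza–Seregin–Šverák [ESS]). Phuc [Ph] extended this to $L^{3,q}$ with $q<\infty$.

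Lions and Masmoudi [LM] proved uniqueness in $L^\infty_tL^n_x$ in dimensions $n\ge4$. To my knowledge the case $n=3$ has remained open. It is, for example, the excluded endpoint in the account in [MNY]. We settle it.

**Theorem 1.** *Let $u\in L^\infty(0,T;L^3(\mathbb R^3))$ be a very weak solution with datum $u_0\in L^3$. Then $u$ is the only very weak solution in this class with datum $u_0$. After modification on a null set,*
$$u\in C([0,T];L^3)\cap C^\infty((0,T]\times\mathbb R^3).$$

We deduce this from a more general statement. Let $Y=L^{3,\infty}(\mathbb R^3)$, and set
$$
\|f\|_Y=\sup_{0<|E|<\infty}|E|^{-2/3}\!\int_E|f|,\qquad
[f]_r=\sup_{0<|E|\le r^3}|E|^{-2/3}\!\int_E|f|,\qquad
d(f)=\lim_{r\to0}[f]_r .
$$
Every very weak solution in $L^\infty(0,T;Y)$ has a representative that is continuous from $[0,T]$ into $\mathcal D'$ (see §2.1). We always use this representative.

**Theorem 2.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $u\in L^\infty(0,T;Y)$ be a very weak solution with datum $u_0\in Y$, and suppose that*
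$$d(u(t))<\varepsilon\quad\text{for each }t\in[0,T].\tag{1.1}$$
*Then $u\in L^4((0,T)\times\mathbb R^3)$, and $u$ is the only such solution with datum $u_0$. If also $u_0\in L^2$, then $u$ is a Leray–Hopf solution and satisfies the energy equality.*

*Condition (1.1) holds automatically if $u\in L^\infty(0,T;L^{3,q})$ for some $q<\infty$.*

The limit defining $d(u(t))$ is not assumed to be uniform in $t$. We make no claim about solutions in $L^\infty_tY$ that violate (1.1). In contrast with the Lorentz scale, enlarging $L^3$ to $\dot F^0_{3,q}$ with $q>2$ destroys uniqueness, even for continuous solutions (Fujii [F]).

### 1.2. The quintic wave equation

Consider real-valued solutions of
$$\partial_t^2u-\Delta u+\mu u^5=0,\qquad x\in\mathbb R^3,\quad \mu=\pm1.\tag{1.2}$$
Write $\vec u=(u,\partial_tu)$ and $\mathcal H=\dot H^1\times L^2$. A *weak solution* on a compact interval $J$ is a distributional solution with $\vec u\in L^\infty(J;\mathcal H)$. Since $\partial_t^2u\in L^\infty_t\dot H^{-1}$, we may take $\vec u$ weakly continuous in $\mathcal H$. A weak solution is *strong* if $u\in L^5(J;L^{10})$.

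**Previous results.** Uniqueness of weak solutions for subquintic powers is due to Ginibre and Velo [GV]. For the energy-critical power, unconditional uniqueness is known in dimensions $n\ge4$, by Planchon [Pl] and Bulut, Czubak, Li, Pavlović and Zhang [B+].

In dimension three, Shatah and Struwe [SS] constructed global strong solutions for $\mu=1$. Uniqueness is known under extra hypotheses: a Strichartz bound [SS], an energy inequality together with extra integrability (Struwe [St]), or local energy inequalities (Masmoudi–Planchon [MP]). The unconditional problem is recorded as open in November 2026 by Liu, Meng and Sun [LMS], whose method stops at the false $L^2_tL^\infty_x$ Strichartz estimate.

**Theorem 3.**

1. *If $\mu=1$, every weak solution of (1.2) on $[0,T]$ is strong. In particular, it conserves energy and is determined by $\vec u(0)$.*
2. *For either sign, every weak solution with $\vec u\in C([0,T];\mathcal H)$ is strong. Hence uniqueness holds in $C([0,T];\mathcal H)$.*

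Continuity cannot be dropped when $\mu=-1$. The type II solutions of [KST] are bounded in $\mathcal H$ and blow up as $t\downarrow0$. They are therefore weak solutions on an interval $[0,T]$, and they differ from the local strong solution with the same data at $t=0$.

### 1.3. Method

Chen, Holmer and Shen [CHS] prove uniqueness in $L^\infty_tH^1$ for the defocusing energy-critical NLS. Their key observation is that the energy of a weak solution is lower semicontinuous in time. At a time when the energy is nearly maximal, the solution is therefore nearly continuous in norm. A perturbative *threshold theorem* applies at that time, and energy conservation propagates the conclusion.

Each of our two problems lacks one ingredient of this argument.

For Navier–Stokes, there is no conservation law at the critical level. We instead select the time *inside the set of bad times*. This gives control only on that set, and we carry the control across its complementary intervals by $L^2$ estimates. These estimates follow Seregin–Šverák [SeS] and Barker–Seregin–Šverák [BSS].

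For the wave equation, no threshold theorem was available. We prove one without estimating the difference of two solutions. We measure Strichartz norms on intervals of length $\lambda/N$ at frequency $N$, where they are finite a priori, and we induct on $\lambda$. Frequency-dependent time intervals are a known device in other dispersive problems; see [BGT, KT].

Throughout, $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^3)$. Implicit constants are absolute unless indicated.

## 2. Proofs for the Navier–Stokes equations

### 2.1. Preliminaries

We use the conventions $(f\otimes g)_{ij}=f_ig_j$, $(\operatorname{div}F)_i=\partial_jF_{ij}$ and $F:\nabla z=F_{ij}\partial_jz_i$. Let $\mathbb P$ be the Leray projection, and define
$$B_a(u,v)(t)=\int_a^te^{(t-s)\Delta}\mathbb P\operatorname{div}(u\otimes v)(s)\,ds .$$
The convolution kernel of $e^{s\Delta}\mathbb P\operatorname{div}$ is bounded in absolute value by
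$$k_s(x)=C(|x|+\sqrt s)^{-4}.$$
We use the standard inequalities
$$
\|e^{t\Delta}f\|_\infty\lesssim t^{-1/2}\|f\|_Y,\qquad
\|f\|_4^4\lesssim\|f\|_Y^3\|f\|_\infty,\qquad
\|f\|_4^4\lesssim\|f\|_Y^2\|f\|_6^2.\tag{2.1}
$$
Since $\|k_s\|_{6/5}\lesssim s^{-3/4}$, the weak Young inequality $L^{6/5}*L^{3/2,\infty}\subset L^2$ gives
$$\|B_a(u,u)(t)\|_2\lesssim (t-a)^{1/4}\|u\|_{L^\infty_tY}^2.\tag{2.2}$$
Moreover $B_a(u,u)$ is continuous in $L^2$, being a time convolution of an integrable function with a bounded one.

A very weak solution $u\in L^\infty(0,T;Y)$ agrees almost everywhere with $U=e^{t\Delta}u_0-B_0(u,u)$; see [FLT]. Indeed, spatial mollifications of $\operatorname{curl}(u-U)$ are bounded solutions of the heat equation with zero data, so they vanish. For almost every $t$, the field $(u-U)(t)$ is then harmonic and lies in $L^2+L^4$, so it is zero.

We replace $u$ by $U$, which is continuous into $\mathcal D'$. The semigroup law gives, for all $a\le t$,
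$$u(t)=e^{(t-a)\Delta}u(a)-B_a(u,u)(t).\tag{2.3}$$

A bounded sequence in $Y$ that converges in $\mathcal D'$ converges weakly in $L^2_{\rm loc}$. The suprema defining $\|\cdot\|_Y$ and $[\cdot]_r$ may be taken over bounded sets, so both norms are lower semicontinuous along such sequences. Hence $\|u(t)\|_Y\le\|u\|_{L^\infty_tY}$ for *every* $t$, and
$$t\mapsto[u(t)]_r\ \text{ is lower semicontinuous for each }r>0.\tag{2.4}$$

From now on, a *solution on $[a,b]$* is a bounded, divergence-free map $u:[a,b]\to Y$ that is continuous into $\mathcal D'$ and satisfies (2.3).

We also need the linear energy identity. Let $z(s)\in L^2$ be divergence-free, let $F\in L^2((s,s')\times\mathbb R^3)$, and put
$$z(t)=e^{(t-s)\Delta}z(s)-\int_s^te^{(t-\tau)\Delta}\mathbb P\operatorname{div}F(\tau)\,d\tau.$$
Then $z\in C([s,s'];L^2)\cap L^2(s,s';H^1)$, the function $\|z\|_2^2$ is absolutely continuous, and
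$$\tfrac12\tfrac{d}{dt}\|z\|_2^2+\|\nabla z\|_2^2=\int F:\nabla z.\tag{2.5}$$
Finally, by density and the embedding $H^1\subset L^4$,
$$\int (z\otimes u):\nabla z=0\qquad\text{if }z\in H^1,\ u\in L^4,\ \operatorname{div}u=0.\tag{2.6}$$

### 2.2. The threshold lemma

The next lemma is a version of the perturbation theory of Kato [K] and Meyer [Me]. We include the proof.

**Lemma 4.** *There is an absolute $\varepsilon\in(0,1/8]$ such that the following holds whenever $0<b-a\le r^2$.*

1. *If $f\in Y$ is divergence-free and $[f]_r\le\varepsilon$, there is a solution $v$ on $[a,b]$ with $v(a)=f$ and*
$$[v(t)]_r+(t-a)^{1/2}\|v(t)\|_\infty\le4\varepsilon\qquad(a<t\le b).$$
*It belongs to $L^4((a,b)\times\mathbb R^3)$.*
2. *Two solutions on $[a,b]$ coincide if they agree at $a$ and both satisfy $[\,\cdot\,]_r\le4\varepsilon$ throughout $[a,b]$.*

*Proof.* Take $a=0$ and write $B=B_0$. With suprema over $0<t\le b$, put
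$$\alpha(u)=\sup[u(t)]_r,\qquad\beta(u)=\sup t^{1/2}\|u(t)\|_\infty,\qquad\gamma(u)=\sup\|u(t)\|_Y.$$

Suppose that $\rho\le r$, $0\le g\le m\rho^{-3}$ and $\int g\le m$. Then $\int g|F|\le m\rho^{-3}\sup_{|E|=\rho^3}\int_E|F|$ for any $F$. The decreasing rearrangement of $f$ satisfies $f^*(\sigma)\le[f]_r\sigma^{-1/3}$ for $\sigma\le r^3$. Together with the Hardy–Littlewood inequality, this gives
$$\int g|f|\le m\rho^{-1}[f]_r,\qquad\int g|f_1||f_2|\le3m\rho^{-2}[f_1]_r[f_2]_r.\tag{2.7}$$
The first bound, applied to the heat kernel, gives $\beta(e^{t\Delta}f)\le[f]_r$. Translation invariance gives $\alpha(e^{t\Delta}f)\le[f]_r$ and $\gamma(e^{t\Delta}f)\le\|f\|_Y$.

We claim that, for an absolute constant $C_0\ge1$,
$$
\begin{aligned}
\alpha(B(u,v))&\le C_0\,\alpha(u)\alpha(v),\\
\beta(B(u,v))&\le C_0\big(\alpha(u)\alpha(v)+\beta(u)\beta(v)\big),\\
\gamma(B(u,v))&\le C_0\,\beta(u)\gamma(v).
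\end{aligned}\tag{2.8}
$$

For the first bound, let $|E|=\ell^3$ with $\ell\le r$. For $s\le r^2$, the function $g=k_s*1_E$ is admissible in (2.7) with $m=Cs^{-1/2}\ell^3$ and $\rho=\max(\ell,\sqrt s)$. Hence
$$
\int_E|B(u,v)(t)|\lesssim\alpha(u)\alpha(v)\int_0^\infty\frac{\ell^3\,ds}{\sqrt s\,\max(\ell^2,s)}=4\ell^2\alpha(u)\alpha(v).
$$

For the second bound, apply (2.7) to translates of $k_{t-s}$ when $s<t/2$, and use $\|k_{t-s}\|_1\lesssim(t-s)^{-1/2}$ when $s>t/2$. This gives
$$
\|B(u,v)(t)\|_\infty\lesssim\alpha(u)\alpha(v)\int_0^{t/2}\frac{ds}{(t-s)^{3/2}}+\beta(u)\beta(v)\int_{t/2}^t\frac{ds}{s\sqrt{t-s}},
$$
and both integrals are $O(t^{-1/2})$. The third bound follows from $\int_0^t(t-s)^{-1/2}s^{-1/2}\,ds=\pi$.

Take $\varepsilon=1/(32C_0)$. The map $v\mapsto e^{t\Delta}f-B(v,v)$ is a contraction on the ball $\alpha(v)+\beta(v)\le4\varepsilon$. By the third bound in (2.8), the Picard iterates starting from $0$ satisfy $\gamma\le2\|f\|_Y$, and so does their limit $v$. By (2.1), $\|v(t)\|_4^4\lesssim\|f\|_Y^3\,t^{-1/2}$, which is integrable. This proves (1).

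For (2), the difference $w=u-v$ satisfies $w=-B(w,u)-B(v,w)$. Thus $\alpha(w)\le8C_0\varepsilon\,\alpha(w)=\alpha(w)/4$, so $w=0$. ∎

This $\varepsilon$ is the constant in Theorem 2.

### 2.3. Intervals without bad times

**Lemma 5.** *Let $u$ be a solution on $[a,b]$ with $u\in L^4_{\rm loc}((a,b);L^4)$.*

1. *Then $u\in L^4((a,b);L^4)$.*
2. *If also $[u(a)]_r\le\varepsilon$ and $b-a\le r^2$, then $u$ is the solution of Lemma 4(1) with datum $u(a)$. In particular, $[u(t)]_r\le4\varepsilon$ on $[a,b]$.*

*Proof.* Take $a=0$, and let $M=\sup_t\|u(t)\|_Y$.

(1) Put $h=e^{t\Delta}u(0)$ and $z=u-h$. By (2.1) and (2.2),
$$\|h(t)\|_\infty\lesssim Mt^{-1/2},\qquad\|h(t)\|_4^4\lesssim M^4t^{-1/2},\qquad\|z(t)\|_2\lesssim M^2t^{1/4}.$$
On compact subintervals of $(0,b)$, identity (2.5) applies to $z$ with
$$F=u\otimes u=z\otimes u+h\otimes u.$$
The first term contributes nothing, by (2.6). Therefore
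$$
\tfrac d{dt}\|z\|_2^2+\|\nabla z\|_2^2\le\|h\otimes u\|_2^2\le\big(\|h\|_\infty\|z\|_2+\|h\|_4^2\big)^2\le C(M)\,t^{-1/2}.
$$
Integrate over $[s,s']$, and let $s\downarrow0$ and $s'\uparrow b$. This gives $\nabla z\in L^2((0,b);L^2)$. By (2.1) and Sobolev's inequality, $\|z\|_4^4\lesssim M^2\|\nabla z\|_2^2$. So both $z$ and $h$ belong to $L^4((0,b);L^4)$.

(2) Let $v$ be the solution from Lemma 4(1), and put $w=u-v$. The linear parts cancel, so (2.2) gives $\|w(t)\|_2^2=O(t^{1/2})$. Apply (2.5) to $w$ with $F=w\otimes u+v\otimes w$, and use (2.6):
$$\tfrac12\tfrac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\|v\|_\infty\|w\|_2\|\nabla w\|_2 .$$
Since $\|v(t)\|_\infty^2\le16\varepsilon^2/t\le1/(4t)$, we obtain
$$\tfrac d{dt}\|w\|_2^2\le\tfrac1{8t}\|w\|_2^2.$$
Thus $t^{-1/8}\|w(t)\|_2^2$ is nonincreasing. It tends to $0$ as $t\downarrow0$, so $w=0$. ∎

### 2.4. Proof of Theorem 2

Define the set of bad times by
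$$
\Sigma=\Big\{t\in[0,T]:\ \int_{[0,T]\cap(t-\delta,t+\delta)}\|u(s)\|_4^4\,ds=\infty\ \text{ for all }\delta>0\Big\}.
$$
This set is compact. If $(a,b)\subset[0,T]$ is disjoint from $\Sigma$, then $u\in L^4_{\rm loc}((a,b);L^4)$, and Lemma 5(1) gives integrability up to both endpoints. Consequently $\Sigma$ has no isolated points.

Suppose, for a contradiction, that $\Sigma\ne\emptyset$.

**Step 1: selection inside $\Sigma$.** We find $r>0$ and an open interval $J$ such that
$$|J|\le r^2,\qquad J\cap\Sigma\ne\emptyset,\qquad[u(t)]_r\le\varepsilon\ \text{ for all }t\in J\cap\Sigma.\tag{2.9}$$

When $u\in L^\infty_tL^3$, this is the selection of [CHS], restricted to $\Sigma$. Choose $t_*\in\Sigma$ with
$$\|u(t_*)\|_3^3>\sup_{t\in\Sigma}\|u(t)\|_3^3-\varepsilon^3/256.$$
Weak continuity in $L^3$ and Clarkson's inequality
$$\big\|\tfrac{f-g}2\big\|_3^3+\big\|\tfrac{f+g}2\big\|_3^3\le\tfrac12\big(\|f\|_3^3+\|g\|_3^3\big)$$
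give $\limsup_{\Sigma\ni t\to t_*}\|u(t)-u(t_*)\|_3\le\varepsilon/4$. Choose $r$ with $[u(t_*)]_r\le\varepsilon/2$. Since $[f]_r\le\|f\|_3$, any sufficiently short interval $J$ around $t_*$ satisfies (2.9).

In the general case, semicontinuity enters through Baire's theorem. The sets
$$\Sigma_n=\{t\in\Sigma:[u(t)]_{1/n}\le\varepsilon\},\qquad n\ge1,$$
are closed by (2.4), and they cover $\Sigma$ by (1.1). Some $\Sigma_n$ therefore has nonempty interior relative to $\Sigma$. This gives (2.9) with $r=1/n$.

**Step 2: filling the gaps.** Since $\Sigma$ has no isolated points, there are $t_1<t_2<t_3$ in $J\cap\Sigma$. Let $t\in[t_1,t_3]\setminus\Sigma$, and put
$$a=\max(\Sigma\cap[t_1,t]).$$
Then $[u(a)]_r\le\varepsilon$, $\,0<t-a\le r^2$, and $(a,t)\cap\Sigma=\emptyset$. Lemma 5(2) on $[a,t]$ gives $[u(t)]_r\le4\varepsilon$. Together with (2.9), this shows that
$$[u(t)]_r\le4\varepsilon\qquad\text{for all }t\in[t_1,t_3].$$

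**Step 3: contradiction.** By Lemma 4(2), $u$ coincides on $[t_1,t_3]$ with the solution of Lemma 4(1) with datum $u(t_1)$. So $u\in L^4((t_1,t_3);L^4)$, which contradicts $t_2\in\Sigma$.

Hence $\Sigma=\emptyset$, and by compactness $u\in L^4((0,T)\times\mathbb R^3)$.

**Uniqueness.** Let $u$ and $u'$ satisfy the hypotheses with the same datum. Both belong to $L^4_{t,x}$. Put
$$a=\sup\{t:u=u'\text{ on }[0,t]\}.$$
By continuity in $\mathcal D'$, $u(a)=u'(a)$. If $a<T$, use (1.1) to choose $r$ with $[u(a)]_r\le\varepsilon$ and $a+r^2\le T$. Lemma 5(2) gives $u=u'$ on $[a,a+r^2]$, a contradiction. So $a=T$.

**Energy equality.** If $u_0\in L^2$, apply (2.5) on $[0,T]$ with $z=u$ and $F=u\otimes u\in L^2_{t,x}$. Then $u\in C_tL^2\cap L^2_tH^1$, and (2.6) gives the energy equality.

**Lorentz spaces.** Suppose $u\in L^\infty_tL^{3,q}$ with $q<\infty$. We may increase $q$, so assume $q\ge3$. Since $L^{3,q}$ is reflexive, continuity in $\mathcal D'$ gives $u(t)\in L^{3,q}$ for every $t$. Bounded functions $g\in L^{3,q}$ are dense in $L^{3,q}$, and
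$$[f]_r\le\|f-g\|_Y+r\|g\|_\infty.$$
Hence $d(u(t))=0$ for every $t$. ∎

### 2.5. Proof of Theorem 1

Uniqueness is contained in Theorem 2. For regularity we use two published results.

- Each divergence-free $u_0\in L^3$ has a maximal mild solution $v\in C([0,T^*);L^3)$, which is smooth for $0<t<T^*$ (Kato [K]).
- If $T^*<\infty$, then $\sup_{t<T^*}\|v(t)\|_3=\infty$ ([ESS]; see [GKP] for this formulation with $L^3$ data).

By Theorem 2, $u=v$ on $[0,T']$ whenever $T'\le T$ and $T'<T^*$. Since $u$ is bounded in $L^3$, we must have $T^*>T$. Thus $u=v$ on $[0,T]$. ∎

The theorem of [ESS] is used only here. The uniqueness statement does not depend on it.

## 3. Proofs for the wave equation

### 3.1. Preliminaries

We use the following standard facts [SS, BG]. For either sign, strong solutions are continuous in $\mathcal H$ and are determined by their data at any one time. They conserve the energy
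$$\mathcal E(\vec u)=\tfrac12\|\vec u\|_{\mathcal H}^2+\tfrac\mu6\|u\|_6^6 .$$
For $\mu=1$, every datum in $\mathcal H$ has a global solution that is strong on each compact interval.

Let $N$ and $L$ range over $2^{\mathbb Z}$. Fix a smooth radial function $0\le\chi\le1$ that equals $1$ on $|\xi|\le1$ and is supported in $|\xi|\le2$. Let $P_{\le N}$ have symbol $\chi(\xi/N)$. Put $P_N=P_{\le N}-P_{\le N/2}$ and $u_N=P_Nu$. Define
$$\|z\|_{S_N(I)}=\|\vec z\|_{L^\infty(I;\mathcal H)}+N^{-1/4}\|z\|_{L^4(I;L^\infty)}.$$

Write $\Box=\partial_t^2-\Delta$. If $\Box z=F_1+F_2$ on $I$ and $s\in I$, the classical Strichartz inequality [Str, LS] states that
$$
\|z\|_{L^4_{t,x}}+\|\vec z\|_{L^\infty_t(\dot H^{1/2}\times\dot H^{-1/2})}\lesssim\|\vec z(s)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|F_1\|_{L^1_t\dot H^{-1/2}}+\|F_2\|_{L^{4/3}_{t,x}}.
$$
Suppose that $z$ has frequencies in $N/2\le|\xi|\le2N$ and $\Box z=P_N(G_1+G_2)$. Multiply the inequality by $N^{1/2}$, and apply the Bernstein inequalities $L^4\to L^\infty$ and $L^1\to L^{4/3}$. Each costs $N^{3/4}$, so
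$$
\|z\|_{S_N(I)}\lesssim\|\vec z(s)\|_{\mathcal H}+\|G_1\|_{L^1(I;L^2)}+N^{5/4}\|G_2\|_{L^{4/3}(I;L^1)}.\tag{3.1}
$$
The constant is independent of $I$ and $N$.

For a weak solution $u$ we have $u^5\in L^\infty_tL^{6/5}$. Hence $u_N\in W^{2,\infty}_tL^2$, and $u_N$ satisfies Duhamel's formula from every initial time.

### 3.2. A nonlinear estimate on short intervals

Let $u$ be a weak solution on a compact interval $J$, with $\sup_J\|\vec u\|_{\mathcal H}\le M$. For $\lambda>0$, define
$$
A(\lambda)=\sup_N\ \sup_{I\subset J,\ |I|\le\lambda/N}N^{-1/4}\|u_N\|_{L^4(I;L^\infty)},
$$
where $I$ ranges over intervals. The function $A$ is nondecreasing, and
$$A(\lambda)\lesssim\lambda^{1/4}M,\qquad A(2\lambda)\le2^{1/4}A(\lambda).\tag{3.2}$$
The first bound follows from Bernstein's inequality $\|u_N\|_\infty\lesssim N^{1/2}M$. The second follows by halving intervals.

Put
$$
e_N=\sup_{t\in J}\|P_N\vec u(t)\|_{\mathcal H},\qquad(\mathcal Te)_N=\sum_L\min(L/N,N/L)^{1/8}e_L .
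$$
The operator $\mathcal T$ is convolution with a positive summable sequence. Its norm on $\ell^2$ and on $\ell^\infty$ is at most $\kappa=\sum_{j\in\mathbb Z}2^{-|j|/8}$. In particular, $e_N\le M$ and $(\mathcal Te)_N\le\kappa M$.

Let $u_N^s$ denote the free wave with data $P_N\vec u(s)$ at time $s$.

**Lemma 6.** *If $s\in I\subset J$ and $|I|\le\lambda/N$, then*
$$\|u_N-u_N^s\|_{S_N(I)}\lesssim\big(A(\lambda)^4+MA(\lambda)^3\big)(\mathcal Te)_N .$$
*The implicit constant is absolute. In particular, it does not depend on $\lambda$.*

*Proof.* Write $A=A(\lambda)$, and take all time norms over $I$. Split $u=g+h$ with $g=P_{\le N/32}u$. The Fourier support of $g^5$ lies in $|\xi|\le5N/16$, so $P_N(g^5)=0$. Hence $P_N(u^5)=P_N(G_1+G_2)$, where
$$G_1=(u^5-g^5)1_{\{|h|\le|g|\}},\qquad G_2=(u^5-g^5)1_{\{|h|>|g|\}}.$$
These satisfy $|G_1|\lesssim|g|^4|h|$ and $|G_2|\lesssim|h|^5$.

*The term $G_1$.* For $L\le N/32$ we have $|I|\le\lambda/L$. Therefore
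$$\|g\|_{L^4L^\infty}\le\sum_{L\le N/32}L^{1/4}A\lesssim N^{1/4}A .$$
Also,
$$\|h\|_{L^\infty L^2}\lesssim\sum_{L>N/32}L^{-1}e_L\lesssim N^{-1}(\mathcal Te)_N .$$
Hölder's inequality gives
$$\|G_1\|_{L^1L^2}\lesssim A^4(\mathcal Te)_N.\tag{3.3}$$

*The term $G_2$.* For $L>N/32$, divide $I$ into $O(L/N)$ intervals of length at most $\lambda/L$. The number of intervals does not depend on $\lambda$. Summing fourth powers gives
$$\|u_L\|_{L^4L^\infty}\lesssim(L/N)^{1/4}L^{1/4}A .$$
Interpolate with $\|u_L\|_{L^\infty L^2}\lesssim L^{-1}e_L$:
$$
\|u_L\|_{L^{20/3}L^5}\le\|u_L\|_{L^4L^\infty}^{3/5}\|u_L\|_{L^\infty L^2}^{2/5}\lesssim N^{-1/4}(N/L)^{1/10}A^{3/5}e_L^{2/5}.
$$
In this range, $e_L\lesssim(L/N)^{1/8}(\mathcal Te)_N$. The remaining factor $(N/L)^{1/20}$ is summable over $L>N/32$, so
$$\|h\|_{L^{20/3}L^5}\lesssim N^{-1/4}A^{3/5}(\mathcal Te)_N^{2/5}.$$
Taking fifth powers,
$$N^{5/4}\|G_2\|_{L^{4/3}L^1}\lesssim A^3(\mathcal Te)_N^2\lesssim MA^3(\mathcal Te)_N.\tag{3.4}$$

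Apply (3.1) to $u_N-u_N^s$, which has zero data at $s$, and insert (3.3) and (3.4). ∎

### 3.3. The threshold theorem

**Proposition 7.** *For each $M\ge1$ there is $\eta=\eta(M)>0$ with the following property. Let $u$ be a weak solution of (1.2) on $[0,T]$, with either sign, such that $\sup_t\|\vec u(t)\|_{\mathcal H}\le M$. If $t_0\in[0,T]$ and*
$$\limsup_{t\to t_0}\|\vec u(t)-\vec u(t_0)\|_{\mathcal H}\le\eta,$$
*then $u$ is strong on a neighbourhood of $t_0$ in $[0,T]$.*

*Proof.* **Step 1: the free waves are small.** Let $c_N=\|P_N\vec u(t_0)\|_{\mathcal H}$, so that $c\in\ell^2$. Choose $N_0$ with $c_N\le\eta$ for $N>N_0$. Choose a compact interval $J$, a neighbourhood of $t_0$ in $[0,T]$, so short that
$$\sup_{t\in J}\|\vec u(t)-\vec u(t_0)\|_{\mathcal H}\le2\eta,\qquad(N_0|J|)^{1/4}M\le\eta .$$
Define $A$ and $e$ using this $J$. Then
$$N^{-1/4}\|u_N^s\|_{L^4(J;L^\infty)}\lesssim\eta\qquad\text{for all }N\text{ and all }s\in J.\tag{3.5}$$
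For $N>N_0$, this follows from (3.1) and $e_N\le3\eta$. For $N\le N_0$, Bernstein's inequality bounds the left side by $C(N|J|)^{1/4}M$.

**Step 2: induction on $\lambda$.** By (3.5) and Lemma 6, there is an absolute constant $C_1$ such that
$$A(\lambda)\le C_1\eta+C_1M\big(A(\lambda)^4+MA(\lambda)^3\big)\qquad\text{for all }\lambda>0.\tag{3.6}$$
Put
$$\theta=(4C_1\eta)^4+M(4C_1\eta)^3,$$
and take $\eta$ so small that $M\theta\le\eta$.

By (3.2), $A(\lambda)\le2C_1\eta$ for all sufficiently small $\lambda$. Whenever $A(\lambda)\le2C_1\eta$, (3.2) gives $A(2\lambda)\le4C_1\eta$. Then (3.6) improves this to
$$A(2\lambda)\le C_1\eta+C_1M\theta\le2C_1\eta.$$
Hence $A(\lambda)\le2C_1\eta$ for every $\lambda>0$.

**Step 3: summation over frequencies.** For each $N$, apply Lemma 6 with $I=J$, $s=t_0$ and $\lambda=N|J|$. Estimate $u_N^{t_0}$ by (3.1). With an absolute constant $C_2$, this gives
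$$e_N\le\|u_N\|_{S_N(J)}\le C_2c_N+C_2\theta\,(\mathcal Te)_N.\tag{3.7}$$
Our second and last requirement on $\eta$ is $C_2\kappa\theta\le1/2$. Since $\mathcal T$ is positive, we may iterate (3.7). Since $e\in\ell^\infty$, the remainder $(C_2\theta\mathcal T)^je$ tends to zero. We obtain the componentwise bound
$$e\le C_2\sum_{j\ge0}(C_2\theta\mathcal T)^jc .$$
The right side belongs to $\ell^2$. By (3.7) again, $\sum_N\|u_N\|_{S_N(J)}^2<\infty$.

Finally,
$$\|u_N\|_{L^5L^{10}}\le\|u_N\|_{L^4L^\infty}^{4/5}\|u_N\|_{L^\infty L^2}^{1/5}\lesssim\|u_N\|_{S_N(J)}.$$
The Littlewood–Paley and Minkowski inequalities now give
$$\|u\|_{L^5(J;L^{10})}^2\lesssim\sum_N\|u_N\|_{L^5(J;L^{10})}^2<\infty.\qquad∎$$

### 3.4. Proof of Theorem 3

If $\vec u$ is continuous in $\mathcal H$, Proposition 7 applies at every time. Part (2) follows by compactness.

For part (1) we follow the energy defect argument of [CHS]. Let $\mu=1$, and put
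$$M=\max\big(1,\sup_t\|\vec u(t)\|_{\mathcal H}\big),\qquad\eta=\eta(M),\qquad\mathcal E^*=\sup_{t\in[0,T]}\mathcal E(\vec u(t))<\infty .$$
For $t,s\in[0,T]$,
$$
\begin{aligned}
\tfrac12\|\vec u(t)-\vec u(s)\|_{\mathcal H}^2={}&\mathcal E(\vec u(t))-\mathcal E(\vec u(s))-\langle\vec u(t)-\vec u(s),\vec u(s)\rangle_{\mathcal H}\\
&+\tfrac16\big(\|u(s)\|_6^6-\|u(t)\|_6^6\big).
\end{aligned}
$$
Let $t\to s$. The inner product tends to zero by weak continuity. The last term has nonpositive upper limit, by weak lower semicontinuity of the $L^6$ norm. Therefore
$$\limsup_{t\to s}\|\vec u(t)-\vec u(s)\|_{\mathcal H}^2\le2\big(\mathcal E^*-\mathcal E(\vec u(s))\big).\tag{3.8}$$

Choose $t_0$ with $\mathcal E(\vec u(t_0))\ge\mathcal E^*-\eta^2/2$. Let $v$ be the global strong solution with $\vec v(t_0)=\vec u(t_0)$. The set
$$Z=\{t\in[0,T]:\vec u(t)=\vec v(t)\}$$
contains $t_0$, and it is closed by weak continuity.

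Let $s\in Z$. Since $v$ conserves energy, $\mathcal E(\vec u(s))=\mathcal E(\vec u(t_0))$. By (3.8) and Proposition 7, $u$ is strong near $s$. Uniqueness of strong solutions then gives $\vec u=\vec v$ near $s$. So $Z$ is also open in $[0,T]$.

Hence $Z=[0,T]$, and $u=v$ is strong. ∎
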